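\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\ass}[2]{\vskip0.3cm\noindent{\bf {#1}}. {\sl {#2}}\vskip0.3cm\noindent}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gt}{\mathfrak{t}}
\newcommand{\gj}{\mathfrak{j}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gw}{\mathfrak{w}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cC}{{\cal C}}
\newcommand{\hi}{\hat{\imath}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Very ramified supercuspidal representations:\\ endoscopy in every residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Introduction}

Let $F$ be a finite extension of ${\mathbb Q}_p$. No hypothesis is made on $p$. Let $G$ be a quasi-split connected reductive group over $F$, possibly wildly ramified, and let $\gw$ be a Whittaker datum for $G$. We write $G_z$ for the rigid inner twists of $G$ relative to the centre of its derived group \cite{Ka2}. Every inner form occurs among them. The Kottwitz sign of $G_z$ is $e(G_z)$.

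Let $I^r$ be the ramification subgroups of the Weil group $W_F$, in the upper numbering. We call a bounded discrete parameter $\varphi:W_F\to{}^LG$ {\it $r$-regular} if the identity component of the centralizer of $\varphi(I^r)$ in $\hat G$ is a maximal torus. The centralizer of $\varphi$ is $S_\varphi$, and $S_\varphi^+$ is its cover defined in \cite{Ka2}. An element $\dot s\in S_\varphi^+$ determines an elliptic endoscopic datum, with group $H$. For each of the finitely many elliptic endoscopic data we fix a $z$-pair, with group $H_1$. Then $\varphi$ gives a parameter $\varphi_1$ of $H_1$, which is again $r$-regular if $r$ is large. Transfer is normalized by $\gw$ and $z$ as in \cite{Ka2} 5.3.

\ass{Theorem}{There is a number $r_0$, depending only on $F$ and $G$, such that the following holds for $r\geq r_0$. To each $r$-regular parameter $\varphi$ is attached an explicit set $\Pi_\varphi=\bigsqcup_z\Pi_\varphi(G_z)$ of irreducible supercuspidal representations of the groups $G_z(F)$, with a bijection $\pi\mapsto\langle\pi,\cdot\rangle$ onto the set of characters of the abelian group $\pi_0(S_\varphi^+)$, and:

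(i) Inequivalent parameters have disjoint packets. The set $\Pi_\varphi(G)$ has exactly one $\gw$-generic member, and it corresponds to the trivial character.

(ii) The distribution $S\Theta_\varphi=\sum_{\pi\in\Pi_\varphi(G)}\Theta_\pi$ is stable. Its multiples are the only stable combinations of these characters.

(iii) For every $\dot s\in S_\varphi^+$ and every $z$, the transfer of $S\Theta_{\varphi_1}$ to $G_z(F)$ is
$$e(G_z)\sum_{\pi\in\Pi_\varphi(G_z)}\langle\pi,\dot s\rangle\,\Theta_\pi.$$

Suppose moreover that $G$ is semisimple.

(iv) For the measures of \cite{HII}, every $\pi\in\Pi_\varphi$ has formal degree
$$d(\pi)=|S_\varphi|^{-1}|\gamma(0,\Ad\circ\varphi,\psi)|.$$

(v) These packets have density one in the discrete series of each $G_z(F)$. Precisely, if $L$ is a lattice in $\g_z(F)$ and $U_n=\exp(p^nL)$, then
$$\lim_{n\to\infty}\ \frac{\sum_{\varphi\ r\text{-regular}}\ \sum_{\pi\in\Pi_\varphi(G_z)}d(\pi)\dim\pi^{U_n}}{\sum_{\pi\ \text{square-integrable}}d(\pi)\dim\pi^{U_n}}=1.$$}

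Thus the conjectures on the structure of $L$-packets, on endoscopy, on generic members and on formal degrees hold for almost all of the discrete series of any semisimple $p$-adic group, for instance of $E_8$ over ${\mathbb Q}_2$.

Waldspurger proved the endoscopic identities for the representations of unipotent reduction of $SO(2n+1)$ when $p\geq 6n+4$ \cite{W3}, continuing his work with M\oe glin \cite{MW2}. For general groups, stability and endoscopy of supercuspidal packets were studied by DeBacker and Reeder \cite{DR}, Kaletha \cite{Ka1}, \cite{Ka3}, DeBacker and Spice \cite{DS}, Fintzen, Kaletha and Spice \cite{FKS}, and, in a twisted setting, Oi \cite{Oi}. These works use tamely ramified tori and exclude small primes. In all residual characteristics, the identities are known by global methods for particular groups, such as the classical groups \cite{A2} and $G_2$ \cite{Ta}. Here the group is arbitrary and the torus attached to $\varphi$ may be wildly ramified. Such tori cannot be neglected in (v), since each elliptic torus accounts for a positive proportion of the discrete series.

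Several of our ideas have earlier sources. Howe \cite{Ho} showed that sufficiently regular characters of compact tori give supercuspidal representations in characteristic zero. The use of the Weil representation to normalize such a construction goes back to Duflo; see \cite{Ma} for the $p$-adic orbit method, and \cite{FK} for a recent construction of types by means of double covers. The shape of our character formula, with the Langlands--Shelstad factor $\Delta_{II}$, was found by Kaletha in the tame case and proposed by him as a way to characterize the correspondence \cite{Ka3}, \cite{Ka4}.

The plan of the proof is that of \cite{MW2}, \cite{W3} and \cite{FKS}. Arthur's results \cite{A1} reduce the problem to elliptic elements. Near a semisimple element we express the characters by Fourier transforms of semisimple orbital integrals, and transfer commutes with the Fourier transform. In the wild case the Moy--Prasad filtrations do not give this expression. We use instead lattices scaled root by root, for which the Weil representation has only finitely many models. This gives expansions on neighbourhoods that do not shrink when the depth grows. As a result, an expansion is determined by its values on a fixed compact set of regular elements, much as for real groups. On such a set the endoscopic identity is almost the definition of the transfer factor, so no signs have to be compared at singular elements.

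The theorem is not the whole local Langlands correspondence. It says nothing about parameters that are not $r_0$-regular. We also do not prove that, for wild tori, our parametrization coincides with that of Fargues and Scholze or with the ones known for classical groups.

\bigskip

\section{The results}

\subsection{Notation}

In 1.1, 1.2, 1.5 and in sections 2, 3 and 5, $G$ is any connected reductive group over $F$. Its maximal split central torus is $A_G$. Lie algebras are denoted by gothic letters. We fix a nontrivial character $\psi$ of $F$ and extend the absolute value to $\bar F$. The annihilator of a lattice $L$ under $\psi$, in the dual space, is $L^\perp$. Haar measures on $G(F)$ and on its tori are defined as in \cite{HII}, by the invariant form attached to a Chevalley basis over $\bar F$ and by the self-dual measure on $F$.

Let $\g(\epsilon)$ be the set of $Y\in\g(F)$ whose eigenvalues in a fixed faithful representation have absolute value at most $\epsilon$. For small $\epsilon$, the exponential $Y\mapsto e^Y$ is defined and injective on it. Let $D^G$ be the absolute value of the Weyl discriminant. For a representation $\pi$ with character $\Theta_\pi$, put $\Phi_\pi=(D^G)^{1/2}\Theta_\pi$.

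Let $T$ be a maximal torus, with roots $R$ and absolute Weyl group $W$. Put $\Gamma=Gal(\bar F/F)$. For $\alpha\in R$, let $F_\alpha$ and $F_{\pm\alpha}$ be the fields of definition of $\alpha$ and of $\{\pm\alpha\}$. The root is symmetric if they differ, and then $sgn_\alpha$ is the associated quadratic character of $F_{\pm\alpha}^\times$. For $X\in\gt^*(F)$, put
$$a_\alpha=\langle X,d\alpha^\vee(1)\rangle\in F_\alpha,\qquad m(X)=\min_{\alpha\in R}|a_\alpha|.$$
We say that a statement holds {\it for $X$ large} if it holds once $m(X)$ exceeds a bound that depends only on the objects chosen before $X$. The ratios $|a_\alpha/a_\beta|$ are not restricted. We have:

(1) if $B\subset\gt^*(\bar F)$ is bounded and $X$ is large, then $wX-X\notin B$ for all $w\in W$, $w\neq1$.

Indeed, if $wX-X\in B$, the average of the $w^iX$ is at bounded distance from $X$. It is fixed by $w$, so it is orthogonal to some coroot, and $m(X)$ is bounded.

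Fix a lattice $\gt_0\subset\gt(F)$ on which the exponential converges. Let $\theta$ be a unitary character of $T(F)$. A {\it derivative} of $\theta$ on a lattice $\gt_1\subset\gt_0$ is an $X\in\gt^*(F)$ such that $\theta(e^Z)=\psi\langle X,Z\rangle$ for $Z\in\gt_1$. It is unique modulo the bounded set $\gt_1^\perp\subset\gt^*(F)$. Unless otherwise stated we take $\gt_1=\gt_0$. We say that $\theta$ is large if $X$ is.

Fix $\chi$-data $(\chi_\alpha)$ for $T$ in the sense of \cite{LS1} 2.5, with $\chi_\alpha=1$ for asymmetric $\alpha$. For a subset $R'\subset R$ stable under $\Gamma$ and $-1$, and for $t\in T(F)$ with $\alpha(t)\neq1$ for all $\alpha\in R'$, put
$$\eta_{R'}(t)=\prod_{\alpha\in R'/\Gamma}\chi_\alpha\Big(\frac{\alpha(t)-1}{a_\alpha}\Big),\qquad\eta=\eta_R.$$
These functions are locally constant, and depend on $X$ only through a constant factor. Changing the $\chi$-data multiplies $\eta$ by a character of $T(F)$, cf. \cite{LS1} 3.3.

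For regular $X$, let $\mu_X$ be the measure $\prod_{\alpha>0}|a_\alpha|\cdot dg/dt$ on the coadjoint orbit of $X$. Its Fourier transform is a function $\hat\mu_X$ on the regular semisimple elements of $\g(F)$ \cite{HC2}. Put $\hi^G(X,Y)=D^G(Y)^{1/2}\hat\mu_X(Y)$. Given a lattice $\gt_1$, and for $X$ large, put
$$\hi_1^G(X,Y)=\vol(\gt_1^\perp)^{-1}\int_{\gt_1^\perp}\hi^G(X+b,Y)\,db.$$
Whenever $T$ is moved by a conjugation or an embedding, the lattice $\gt_1$ and the $\chi$-data are moved with it.

\subsection{The representations and their characters}

Let $T$ be elliptic, and let $\theta$ be a large character of $T(F)$, with derivative $X$. In section 2 we construct an irreducible supercuspidal representation $\pi(T,\theta)$ of $G(F)$. It does not change if the data are conjugated, or if the $\chi$-data and $\theta$ are changed so that $\theta\eta$ stays the same.

\ass{Proposition}{Put $\pi=\pi(T,\theta)$.

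(i) The formal degree of $\pi$ is $\vol(T(F)/A_G(F))^{-1}\prod_{\alpha>0}|a_\alpha|$.

(ii) For every small enough lattice $\gt_1$ there is $\epsilon>0$ such that, for $X$ large and all regular semisimple $Y\in\g(\epsilon)$,
$$\Phi_\pi(e^Y)=\hi_1^G(X,Y).$$

(iii) Let $\gamma_0\in G(F)$ be semisimple, with connected centralizer $G_0$, and let ${\cal N}=\{g\in G(F);\ g^{-1}\gamma_0g\in T(F)\}$. For every small enough $\gt_1$ there is $\epsilon>0$ such that, for $X$ large and all $Y\in\g_0(\epsilon)$ with $\gamma_0e^Y$ regular elliptic,
$$\Phi_\pi(\gamma_0e^Y)=\sum_{g\in G_0(F)\backslash{\cal N}/T(F)}c(T,R_g)\,(\theta\eta_{R_g})(g^{-1}\gamma_0g)\ \hi_1^{G_0}(gX,Y).$$
Here $R_g$ is the set of roots that are nontrivial on $g^{-1}\gamma_0g$, and $c(T,R_g)$ is a nonzero constant independent of $\theta$.}

The important point is that $\epsilon$ does not depend on $\theta$. We prove (i) in 2.3, and (ii) and (iii) in section 3. Here are two consequences.

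If $\gamma_0$ is regular, then $G_0$ is a torus and $\hi_1^{G_0}(gX,Y)=\theta(g^{-1}e^Yg)$ for small $Y$. Hence:

(1) let $\cC$ be a set of regular elliptic elements, compact modulo $A_G(F)$; for $\theta$ large and $\gamma\in\cC$,
$$\Phi_\pi(\gamma)=c(T,R)\sum_{g\in G(F)/T(F),\ g^{-1}\gamma g\in T(F)}(\theta\eta)(g^{-1}\gamma g).$$

(2) For $\theta$ and $\theta'$ large, $\pi(T,\theta)\simeq\pi(T',\theta')$ if and only if some element of $G(F)$ carries $T'$ to $T$ and $\theta'\eta'$ to a multiple of $\theta\eta$.

To prove (2), suppose the representations isomorphic. Choose for $\cC$ an open subset of $T(F)$ that fills more than half of $T(F)/A_G(F)$. Choose a compact open subgroup $U$ of $T(F)$ that preserves $\cC$, and such that the conjugates of $\eta$ and $\eta'$ are constant on the $U$-cosets in $\cC$. By 1.1(1), the terms of (1) transform under $U$ by distinct characters. So, after a conjugation, $T'=T$ and $\theta\eta$ is proportional to $\theta'\eta'$ on $\cC$. Their quotient is a multiple of a character of $T(F)$. This character is constant on $\cC$, hence trivial. The converse is the invariance stated before the proposition.

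\subsection{Parameters and packets}

Now $G$ is quasi-split. Choose representatives $T$ for the stable classes of elliptic maximal tori. The $\chi$-data give embeddings $\xi_T:{}^LT\to{}^LG$, cf. \cite{LS1} 2.6. Let $E/F$ be a finite Galois extension splitting all the maximal tori of $G$. Fix $r_1$ such that $I^{r_1}\subset W_E$, and such that $\xi_T(w)=1\rtimes w$ for all $T$ and all $w\in I^{r_1}$.

Let $\varphi$ be $r$-regular, with $r\geq r_1$. Its image normalizes the connected centralizer of $\varphi(I^r)$. The resulting action of $W_F$ on this maximal torus defines a torus over $F$. It embeds in $G$ because $G$ is quasi-split, and it is elliptic because $\varphi$ is discrete. So, up to conjugation, $\varphi=\xi_T\circ\varphi_T$, where $\varphi_T$ is the parameter of a unitary character $\theta$ of one of our groups $T(F)$. A change of $\chi$-data multiplies $\theta$ and $\eta$ by inverse characters. This is the computation showing that $\Delta_{II}\Delta_{III_2}$ is independent of the $\chi$-data, cf. \cite{LS1} 3.3 and 3.5, and \cite{Ka3} 5.2. The class of $\varphi$ therefore amounts to the function $\theta\eta$, up to a constant and up to the action of $W^\Gamma$.

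A coroot $\alpha^\vee$ is a root of $\hat T$. By class field theory, the restriction of $\alpha^\vee\circ\varphi_T$ to $W_E$ corresponds to the character $\theta\circ N_{E/F}\circ\alpha^\vee$ of $E^\times$. For $x$ in a fixed neighbourhood of $0$,
$$(1)\qquad\theta(N_{E/F}(\alpha^\vee(e^x)))=\psi(\tr_{E/F}(a_\alpha x)).$$
A parameter $\xi_T\circ\varphi_T$ is $r$-regular exactly when none of these characters is trivial on $I^r$. So $\theta$ is large if $r$ is large. Conversely, for given $r$, every large enough $\theta$ gives an $r$-regular parameter.

An element of $S_\varphi$ normalizes $\hat T$, and its image $w$ in $W$ fixes the restriction of $\varphi_T$ to $I^{r_1}$. Then $wX-X$ lies in a fixed bounded set. By 1.1(1), for $r$ large,
$$(2)\qquad S_\varphi=\hat T^\Gamma.$$

Consider the admissible embeddings $j:T\to G_z$, up to conjugation by $G_z(F)$, for all $z$. By (2) and \cite{Ka2}, they form a torsor under the group of characters of $\pi_0(S_\varphi^+)$; see also \cite{Ka3} 5.3. Put
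$$\pi_j=\pi(jT,\theta\circ j^{-1}),\qquad\Pi_\varphi=\{\pi_j\}.$$
By 1.2(2) and 1.1(1), the $\pi_j$ are distinct, the set $\Pi_\varphi$ depends only on the class of $\varphi$, and different classes give disjoint sets.

It remains to choose a base point. The pair $(\gw,\psi)$ determines a regular nilpotent orbit ${\cal O}_\gw$ in $\g^*(F)$. An irreducible representation is $\gw$-generic if and only if ${\cal O}_\gw$ occurs in its local character expansion (\cite{MW1}, and \cite{V} for $p=2$). The coefficient of ${\cal O}_\gw$ in the expansion of $\hat\mu_{jX}$ at $0$ is a Shalika germ. By \cite{Sh} and \cite{Ko}, it is nonzero for exactly one class $j_\gw:T\to G$, the one for which the orbit of $jX$ meets the Kostant section attached to ${\cal O}_\gw$. In the formula of these references, $X$ enters only through the $a_\alpha$ for symmetric $\alpha$, modulo norms from $F_\alpha^\times$. So, for $X$ large, the germ does not change when $X$ is moved by a bounded amount. We put
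$$\langle\pi_j,\dot s\rangle=\langle inv(j_\gw,j),\dot s\rangle.$$

\subsection{The identities on elliptic elements}

Put $S\Phi_\varphi=\sum_{\pi\in\Pi_\varphi(G)}\Phi_\pi$. Transfer factors $\Delta$ are taken without the term $\Delta_{IV}$.

\ass{Proposition}{Let $r$ be large and let $\varphi$ be $r$-regular.

(i) On the strongly regular elliptic elements of $G(F)$, the function $S\Phi_\varphi$ is stably invariant. Its multiples are the only combinations of the $\Phi_\pi$, $\pi\in\Pi_\varphi(G)$, with this property.

(ii) For $\dot s\in S_\varphi^+$ and for $\gamma\in G_z(F)$ strongly regular elliptic,
$$\sum_\delta\Delta(\delta,\gamma)S\Phi_{\varphi_1}(\delta)=e(G_z)\sum_{\pi\in\Pi_\varphi(G_z)}\langle\pi,\dot s\rangle\Phi_\pi(\gamma),$$
where $\delta\in H_1(F)$ runs over lifts of the stable classes of $H(F)$ that correspond to $\gamma$.}

The proof occupies section 4.

\subsection{Representations containing a regular character}

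\ass{Proposition}{Suppose that $G$ is semisimple. Fix a lattice $L\subset\g(F)$, an integer $c$, a maximal torus $T$ and a compact set $\cC$ of regular elements of $\gt^*(F)$. Let $n$ be large, $k=[n/2]+c$ and $X\in p^{-n}\cC$. Let $\pi$ be an irreducible unitary representation of $G(F)$ containing a vector $v\neq0$ such that $\pi(e^Y)v=\psi\langle X,Y\rangle v$ for all $Y\in p^kL$.

(i) If $T$ is elliptic, then $\pi\simeq\pi(T,\theta)$ for some $\theta$ whose derivative $X'$ satisfies $m(X')=m(X)$.

(ii) If $T$ is not elliptic, then $\pi$ is not square-integrable.}

This is proved in 2.4. We now deduce the theorem from the three propositions.

\subsection{Proof of the theorem}

The disjointness in (i) was seen in 1.3. By proposition 1.2(ii), the coefficient of ${\cal O}_\gw$ in the local expansion of $\Theta_{\pi_j}$ is its coefficient in $\hat\mu_{jX}$. So $\pi_j$ is $\gw$-generic if and only if $j=j_\gw$.

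We use theorems 6.1 and 6.2 of \cite{A1}. By the first, a combination of elliptic tempered characters that is stable on the elliptic set is stable. By the second, the transfer of such a stable combination from an elliptic endoscopic group is a combination of elliptic tempered characters, hence is determined by its values on the elliptic set. So (ii) and (iii) follow from proposition 1.4.

We prove (iv). The representation $\Ad\circ\varphi$ is the sum of $\hat\gt$ and of representations $Ind_{F_\alpha}^F\xi_\alpha$, for $\alpha\in R/\Gamma$, where $\xi_\alpha$ is a unitary character of $F_\alpha^\times$. Put $\psi_\alpha=\psi\circ\tr_{F_\alpha/F}$. By 1.3(1), $\xi_\alpha(e^x)=\psi_\alpha(a_\alpha x)$ on a fixed neighbourhood of $0$. So $\xi_\alpha$ is ramified, and the sum of its conductor and of the order of $\psi_\alpha$ is $-val_{F_\alpha}(a_\alpha)$. Since Langlands' $\lambda$-factors have modulus $1$,
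$$|\gamma(0,Ind\,\xi_\alpha,\psi)|=|\varepsilon(0,\xi_\alpha,\psi_\alpha)|=|a_\alpha|^{[F_\alpha:F]/2}.$$
The product of these terms is $\prod_{\alpha>0}|a_\alpha|$. The formal degree conjecture is known for tori (\cite{HII}, with its correction). It says that $\vol(T(F))^{-1}=|\hat T^\Gamma|^{-1}|\gamma(0,\hat\gt,\psi)|$. Now (iv) follows from 1.3(2) and proposition 1.2(i).

We prove (v), writing $G$ for $G_z$. Choose $c$ so that, for $n$ large and $k=[n/2]+c$, the exponential induces an isomorphism $p^kL/p^nL\simeq U_k/U_n$. The characters of this group are indexed by the $X\in p^{-n}L^\perp/p^{-k}L^\perp$. Let $\pi^X\subset\pi^{U_n}$ be the corresponding eigenspace. By the Plancherel formula,
$$(1)\qquad\int\dim\pi^X\,d\mu_{Pl}(\pi)=\vol(U_k)^{-1}$$
for every $X$. A square-integrable $\pi$ contributes $d(\pi)\dim\pi^X$ to this integral.

Let $\kappa>0$ be the proportion of regular elliptic elements in $L^\perp$. Given $\epsilon>0$, choose a compact open set $\cC'$ of regular semisimple elements of $L^\perp$, of proportion at least $1-\epsilon$. For $n$ large, $p^{-n}\cC'$ and its elliptic part are unions of cosets of $p^{-k}L^\perp$. By elements of a compact subset of $G(F)$, we can conjugate $\cC'$ into finitely many compact sets $\cC\subset\gt^*(F)$ of regular elements. So proposition 1.5, with a larger $c$, applies to every $X\in p^{-n}\cC'$. If such an $X$ is elliptic, all the mass in (1) comes from $r$-regular packets. If it is not, none comes from the discrete series. The quotient in (v) is therefore at least $(\kappa-\epsilon)/(\kappa+\epsilon)$ for $n$ large. $\square$

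\bigskip

\section{Construction of the representations}

\subsection{Lattices}

Let $T$ be any maximal torus and let $X\in\gt^*(F)$ be regular. Write $\g(F)=\gt(F)\oplus V$, where $V$ is the $T$-stable complement. The form
$$\Omega(A,B)=\langle X,[A,B]\rangle$$
has kernel $\gt(F)$ and is symplectic on $V$. In a Chevalley basis, $\Omega(e_\alpha,e_{-\alpha})=a_\alpha$.

Let ${\cal A}$ be the algebra of $\Gamma$-equivariant families $u=(u_\alpha)_{\alpha\in R}$ in $\bar F$. It acts on $V$ and commutes with $T(F)$. Pulling back $\Omega$ by $u\in{\cal A}^\times$ replaces $a_\alpha$ by $u_\alpha u_{-\alpha}a_\alpha$. The $\Gamma$-equivariant families $(a_\alpha)$ in $\bar F^\times$ with $a_{-\alpha}=-a_\alpha$ fall into finitely many orbits under this action. Fix a representative of each orbit. For our $X$, choose $u$ such that $(u_\alpha u_{-\alpha}a_\alpha)$ is one of these representatives, and such that
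$$(1)\qquad C^{-1}|a_\alpha|^{-1/2}\leq|u_\alpha|\leq C|a_\alpha|^{-1/2},$$
with $C$ independent of $X$. This is automatic for symmetric $\alpha$, and can be arranged for the others. Then $u$ is a $T(F)$-equivariant isomorphism $(V,\Omega^0)\to(V,\Omega)$, where $\Omega^0$ belongs to a fixed finite set of forms.

Fix a lattice $\Lambda\subset V$ stable under the ring of integers of ${\cal A}$. Let $\Lambda^\sharp$ be its dual for $\psi\circ\Omega^0$. We take $\Lambda$ so large that $\Lambda^\sharp\subset2\Lambda$ for each $\Omega^0$. Then fix a lattice $\gt_1\subset\gt_0$ so small that $[\gt_1,\Lambda]\subset p^5\Lambda^\sharp$. Put
$$\cL=u\Lambda,\qquad\cL^\sharp=u\Lambda^\sharp,\qquad\gj=\gt_1\oplus\cL,\qquad\gj^\sharp=\gt_1\oplus\cL^\sharp.$$
The lattice $\cL$ shrinks to $0$ as $m(X)$ tends to infinity.

\ass{Lemma}{For $X$ large, $[\gj,\gj]\subset p^5\gj^\sharp$.}

Proof. Only $[\cL,\cL]$ needs attention. By (1), its component in $\gt$ is $O(m(X)^{-1})$. The bracket of the components along $\alpha$ and $\beta$ contributes $O(|a_\alpha a_\beta|^{-1/2})$ along $\alpha+\beta$. The coroot of $\alpha+\beta$ is a fixed rational combination of $\alpha^\vee$ and $\beta^\vee$, so $|a_{\alpha+\beta}|=O(\max(|a_\alpha|,|a_\beta|))$. The contribution is therefore $O(m(X)^{-1/2}|u_{\alpha+\beta}|)$. $\square$

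\bigskip

The terms of degree $d$ of the Campbell--Hausdorff series have denominators dividing $p^{d-1}$. So $J=\exp\gj$ is a group, $J^\sharp=\exp\gj^\sharp$ is a normal subgroup, and for $A\in p^i\gj$, $B\in\gj$ and $i\geq0$,
$$(2)\qquad\log(e^Ae^B)\in A+B+\tfrac12[A,B]+p^{i+3}[\gj,\gj^\sharp]\subset A+B+p^{i+3}\gj^\sharp.$$
The same holds with the factors exchanged. By successive approximation, $J=\exp(\gt_1)\exp(\cL)$.

We have $(\gj^\sharp)^\perp=\gt_1^\perp\oplus\ad^*(\cL)X$. For $A\in p^i\gj$ and $\xi\in(\gj^\sharp)^\perp$, the lemma gives
$$\Ad^*(e^A)(X+\xi)\in X+\xi+\ad^*(A)X+p^{i+1}(\gj^\sharp)^\perp.$$
So we can remove the second component of $\xi$ step by step, and
$$(3)\qquad X+(\gj^\sharp)^\perp=\Ad^*(J)(X+\gt_1^\perp).$$
By 1.1(1), distinct elements of $X+\gt_1^\perp$ are not conjugate. All of them have centralizer $T$.

\subsection{The inducing representation}

Let $(h,\cS)$ be the smooth Heisenberg representation attached to $(V,\Omega)$ and $\psi$, so that
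$$h(A)h(B)=\psi(\tfrac12\Omega(A,B))\,h(A+B).$$
Let $\cS^\sharp$ be the space of vectors fixed by $h(\cL^\sharp)$. It has dimension $[\cL:\cL^\sharp]^{1/2}$, and the $h(A)$ for $A\in\cL$ act irreducibly on it. On this space $h(A)$ depends only on $A$ modulo $2\cL^\sharp$, and has trace zero unless $A\in\cL^\sharp$. For $Z\in\gt_1$ and $A\in\cL$, define an operator on $\cS^\sharp$ by
$$\rho(e^{Z+A})=\psi\langle X,Z\rangle\,h(A).$$
Since $\psi\langle X,\cdot\rangle$ is trivial on $[\gj,\gj^\sharp]$, relation 2.1(2) shows that $\rho$ is a representation of $J$. The subgroup $J^\sharp$ acts by the character $\psi_X(e^Y)=\psi\langle X,Y\rangle$. The commutator pairing on $J/J^\sharp=\cL/\cL^\sharp$ is $\psi\circ\Omega$, which is nondegenerate. So $\rho$ is the only irreducible representation of $J$ containing $\psi_X$.

Suppose now that $T$ is elliptic. Then $T(F)$ preserves all our lattices. In section 5 we define a representation $\omega$ of $T(F)$ on $\cS$ such that $\omega(t)h(A)\omega(t)^{-1}=h(tA)$. It preserves $\cS^\sharp$. By 5(2), the map $u$ identifies $(\omega,\cS^\sharp)$ with one of finitely many smooth representations that do not depend on $X$. Shrinking $\gt_1$, independently of $X$, we may assume that $\omega(\exp\gt_1)$ is trivial on $\cS^\sharp$.

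Let $\theta$ have derivative $X$ on $\gt_1$. Put $K=T(F)J=T(F)\exp(\cL)$. Since $T(F)\cap J=\exp\gt_1$, we can extend $\rho$ to $K$ by
$$\rho(t)=\theta(t)\omega(t),\qquad t\in T(F).$$
We define $\pi(T,\theta)$ to be the representation of $G(F)$ compactly induced from $\rho$.

\subsection{Irreducibility and formal degree}

Suppose that $g\in G(F)$ intertwines $\rho$. Then it intertwines the character $\psi_X$ of $J^\sharp$, so $X+(\gj^\sharp)^\perp$ meets its image under $g$. By 2.1(3) and the remark that follows it, $g\in JT(F)J=K$. Hence $\pi(T,\theta)$ is irreducible and supercuspidal.

For $X$ large it does not depend on the auxiliary choices. First, $(K,\rho)$ does not depend on $\gt_1$. Next, if $\cL\subset\cL'$, then $K\subset K'$ and $\rho$ is contained in the restriction of $\rho'$. By Frobenius reciprocity and irreducibility, the induced representations are isomorphic. This settles the choice of $\Lambda$ and of $u$. Finally, let $X'\in X+\gt_1^\perp$. Then $a'_\alpha=v_\alpha v_{-\alpha}a_\alpha$ for some $v\in{\cal A}^\times$ close to $1$. The map $v$ is an isomorphism $(V,\Omega')\to(V,\Omega)$ that acts trivially on $\cL/2\cL^\sharp$. By 5(2) it identifies the two representations of $K$.

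By 5(1), a change of $\chi$-data multiplies $\omega$ and $\eta$ by the same character. This gives the invariance announced in 1.2.

The formal degree is $\dim\rho/\vol(K/A_G(F))$. The denominator is $\vol(T(F)/A_G(F))\vol(\cL)$. The numerator is the volume of $\cL$ for the measure that is self-dual for $\psi\circ\Omega$, namely $\prod_{\alpha>0}|a_\alpha|\vol(\cL)$. This proves proposition 1.2(i).

\subsection{Proof of proposition 1.5}

Here all the $|a_\alpha|$ have the order of magnitude of $|p|^{-n}$. By 2.1(1) we can fix $\Lambda$, independently of $n$, so large that $\cL^\sharp\subset p^kL$. Consider the vectors of $\pi$ that are fixed by $\exp\cL^\sharp$ and on which $\exp(p^kL\cap\gt(F))$ acts by $\psi_X$. They form a nonzero space, which is stable under $\exp\gt_1$. Choose an eigenvector for this group. Its character has a derivative $X'$ with $X'-X=O(|p|^{-k})$. The ratios $a'_\alpha/a_\alpha$ are close to $1$, so we can use the same lattices for $X'$ as for $X$. Replacing $X$ by $X'$, we may assume that $\pi$ contains the character $\psi_X$ of $J^\sharp$. Then it contains the representation $\rho$ of $J$.

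Suppose that $T$ is elliptic. Extend $\rho$ to $K$ by means of some $\theta$. The abelian group $K/J$ acts on the finite-dimensional space $Hom_J(\rho,\pi)$, and has an eigenvector. After multiplying $\theta$ by its eigencharacter, we find that $\pi$ contains the representation $\rho$ of $K$. This proves (i).

Suppose that $T$ is not elliptic. Let $\lambda$ be a nontrivial cocharacter of $T$ defined over $F$, and put $y=\lambda(p)$. Decompose $V=V_-\oplus V_0\oplus V_+$ by the sign of the weights of $\lambda$. Fix lattices $\Lambda_\pm\subset V_\pm$, stable under the integers of ${\cal A}$ and dual to each other for $\psi\circ\Omega^0$. Put $\gn_\pm=u\Lambda_\pm$. We may assume $\Lambda$ so large that $\gn_\pm$ and $y^{-1}\gn_\pm$ lie between $\cL^\sharp\cap V_\pm$ and $\cL$. The group
$$Q=\exp(\gj^\sharp+\gn_-+\gn_+)$$
is normal in $J$. It has an Iwahori factorization $Q=\exp(\gn_-)Q_0\exp(\gn_+)$, where $Q_0\subset J^\sharp$ commutes with $y$. The operators $h(\gn_-)$ and $h(\gn_+)$ commute. So $\psi_X$ extends to a character $\vartheta$ of $Q$ that is trivial on $\exp\gn_\pm$, and $\vartheta$ occurs in $\rho$. Let $P\neq0$ be the orthogonal projector of $\pi$ onto its $\vartheta$-eigenspace, and let $v$ be in this space.

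Let $x\in y^{-1}Qy$, which is a subgroup of $J$. If $x\notin Q$, conjugation by $x$ changes $\vartheta$, because $\gn_-+\gn_+$ is self-dual in $V_-\oplus V_+$. Then $\pi(x)v$ is orthogonal to $v$. If $x\in Q$, then $\vartheta(yxy^{-1})=\vartheta(x)$. Put $N=[Q:Q\cap y^{-1}Qy]$, which is greater than $1$. Averaging over $x$ gives
$$\|P\pi(y)v\|^2=N^{-1}\|v\|^2.$$
By the Iwahori factorization, $P\pi(y^i)P=(P\pi(y)P)^i$ and $\vol(Qy^iQ)=N^i\vol(Q)$ for $i\geq1$. So each of the distinct double cosets $Qy^iQ$ contributes $\vol(Q)\|v\|^2$ to $\int_{G(F)}\|P\pi(g)v\|^2dg$. This integral diverges if $v\neq0$. Since $P$ has finite rank, $\pi$ is not square-integrable. $\square$

\bigskip

\section{Proof of proposition 1.2}

\subsection{Near the identity}

Let $\tau$ be the character of $\rho$, extended by zero to $G(F)$. We use the formula for an induced character, cf. \cite{HC1} and the appendix of \cite{BH}. For a test function $f$, and for a regular elliptic $\gamma$,
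$$(1)\qquad\Theta_\pi(f)=\vol(K/A_G(F))^{-1}\int_{G(F)/A_G(F)}\int_{G(F)}f(x)\tau(g^{-1}xg)\,dx\,dg,$$
$$(2)\qquad\Theta_\pi(\gamma)=\sum_{g\in G(F)/K}\tau(g^{-1}\gamma g).$$

Let $Y\in\g(\epsilon)$, and suppose that $e^Y=te^A$ with $t\in T(F)$ and $A\in\cL$. For $X$ large, $A$ is close to $0$, so the eigenvalues of $t$ are close to those of $e^Y$. If $\epsilon$ is small enough in terms of $\gt_1$, this forces $t\in\exp\gt_1$, hence $Y\in\gj$. So, for all $Y\in\g(\epsilon)$,
$$\tau(e^Y)=\dim\rho\cdot\psi\langle X,Y\rangle\,{\bf 1}_{\gj^\sharp}(Y).$$
This is $\dim\rho$ times the average of $\psi\langle\xi,Y\rangle$ over $\xi\in X+(\gj^\sharp)^\perp$.

By 2.1(3), the map $(x,b)\mapsto\Ad^*(x)(X+b)$ is a bijection from $(J/\exp\gt_1)\times\gt_1^\perp$ onto this coset. Its Jacobian is constant, because the $|a_\alpha|$ are the same for all the $X+b$. So (1) shows that, on $\g(\epsilon)$, the function $\Theta_\pi(e^Y)$ is the Fourier transform of the average over $b\in\gt_1^\perp$ of the measures
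$$d(\pi)\int_{G(F)/A_G(F)}\delta_{g(X+b)}\,dg,$$
where $\delta_\xi$ is the Dirac mass at $\xi$. By proposition 1.2(i), this measure is $\mu_{X+b}$. This proves (ii).

\subsection{Descent}

We prove (iii). Only finitely many conjugates of $\gamma_0$ lie in $T(F)$, so ${\cal N}$ is a finite union of double cosets $G_0(F)g_iT(F)$. By 2.3 we may choose $\Lambda$ in terms of $\gamma_0$. We take it so large that the hypothesis of 5(3) holds for each $t=g_i^{-1}\gamma_0g_i$, with $R'=R_{g_i}$. This condition is invariant under $u$, so it does not involve $X$. Then we fix $\gt_1$.

Put $\gamma=\gamma_0e^Y$. Since $Y$ is elliptic, we may assume, after conjugation by $G_0(F)$, that it tends to $0$ with $\epsilon$. In what follows, ``close'' means as close as we wish when $\epsilon$ is small and $X$ is large. We first show:

(1) if $g^{-1}\gamma g\in K$, then $g\in xg_iyT(F)$ for some $i$, with $x\in G_0(F)$, $y$ close to $1$ and $\Ad(x^{-1})Y$ close to $0$.

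The element $g^{-1}\gamma g$ lies in a fixed compact set. By Harish-Chandra's compactness lemma (\cite{HC1}, lemma 19), $g=xg'$ with $x\in G_0(F)$ and $g'$ in a fixed compact set. Then $Y'=\Ad(x^{-1})Y$ is bounded. Let $(g'_\infty,Y'_\infty)$ be a limit of such pairs $(g',Y')$ as $\epsilon\to0$ and $m(X)\to\infty$. The element $Y'_\infty$ is nilpotent, and $g'_\infty$ conjugates $\gamma_0e^{Y'_\infty}$ into $T(F)$. So $Y'_\infty=0$ and $g'_\infty\in{\cal N}$. This proves (1).

The images of the sets $g_iT(F)$ in $G_0(F)\backslash G(F)$ are compact and disjoint. So the index $i$ in (1) is determined by $gK$, and we can treat each index separately in the sum 3.1(2). After conjugating, we assume $g_i=1$. Then $\gamma_0\in T(F)$ and $T\subset G_0$. Write $V=V_0\oplus V_1$, where now $V_0=V\cap\g_0(F)$, and $V_1$ corresponds to the set $R_1$ of roots that are nontrivial on $\gamma_0$. The objects $\cL$, $\cS^\sharp$, $h$ and $\omega$ decompose accordingly. The group $K_0=K\cap G_0(F)$ equals $T(F)\exp(\cL_0)$. With the representation $\rho_0$ built from $\theta$, $\omega_0$ and $h_0$, it is the inducing datum of the analogue $\pi_0$ of $\pi$ for $G_0$. For $t\in T(F)$ close to $\gamma_0$ and $B=B_0+B_1\in\cL$,
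$$(2)\qquad\tau(te^B)=\tr\rho_0(te^{B_0})\cdot\tr(\omega_1(\gamma_0)h_1(B_1)).$$
Next we show:

(3) if $g=xy$ is as in (1) and $\tau(g^{-1}\gamma g)\neq0$, then $g\in G_0(F)K$.

Write $g^{-1}\gamma g=te^B$, with $B\in\cL$ and $t$ close to $\gamma_0$. By (2) and 5(3), $B_1$ belongs to $(1-\gamma_0)\cL_1=(1-t)\cL_1$. This lattice contains $\cL_1^\sharp$. For $A\in p^l\cL_1$ and any $B\in\gj$, relation 2.1(2) gives
$$e^Ate^Be^{-A}=te^{B'},\qquad B'\in B+(t^{-1}-1)A+p^{l+1}\gj^\sharp.$$
If the $V_1$-component of $B$ lies in $p^l(1-t)\cL_1$, we can thus move it into $p^{l+1}(1-t)\cL_1$. In the limit we obtain $k\in J$, close to $1$, such that $(gk)^{-1}\gamma gk\in G_0(F)$. Write $yk=x'e^A$, with $x'\in G_0(F)$ close to $1$ and $A\in V_1$ close to $0$. The map $(A,\gamma')\mapsto e^{-A}\gamma'e^A$ from $V_1\times G_0(F)$ to $G(F)$ is injective near $(0,\gamma_0)$. Hence $A=0$, which proves (3).

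So only the cosets in $G_0(F)K/K=G_0(F)/K_0$ contribute. By (2), and by 3.1(2) for $G_0$, their contribution is
$$\tr\omega_1(\gamma_0)\cdot\Theta_{\pi_0}(\gamma_0e^Y).$$
By 5(3), the first factor is $c(T,R_1)\eta_{R_1}(\gamma_0)|\det(1-\gamma_0;V_1)|^{-1/2}$. The element $\gamma_0$ is central in $G_0$ and $\omega_0(\gamma_0)=1$, so the second factor is $\theta(\gamma_0)\Theta_{\pi_0}(e^Y)$. Finally, $D^G(\gamma)=|\det(1-\gamma_0;V_1)|\,D^{G_0}(Y)$. Assertion (ii) for $G_0$ now gives (iii). $\square$

\bigskip

\section{Proof of proposition 1.4}

\subsection{Transfer for Lie algebras}

We state the known results that we need. None of them involves a hypothesis on $p$. Let $G_0$ be a connected reductive group, let $j:T\to G_0$ be an embedding as a maximal torus, and let $jX$ be regular. Put
$$\hat S^{G_0}(jX,Y)=\sum_{j'}\hi^{G_0}(j'X,Y),$$
where $j'$ runs over the $G_0(F)$-classes of embeddings stably conjugate to $j$. We call this function a stable sum. Waldspurger proved that transfer commutes with the Fourier transform, up to a Weil index \cite{W1}. The fundamental lemma assumed there is supplied by \cite{N} and \cite{W2}. His theorem gives:

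(1) stable sums are stably invariant in $Y$, and those of two inner twists of $G_0$ are proportional at corresponding points;

(2) if $H_0$ is an endoscopic group of $G_0$ and $j_H:T\to H_0$ is an embedding with $j_HX$ regular for $G_0$, then
$$\sum_{Y_H}\Delta(Y_H,Y)\hat S^{H_0}(j_HX,Y_H)=c\sum_j\Delta(j_HX,jX)\,\hi^{G_0}(jX,Y).$$

Here $Y_H$ runs over stable classes, and $j$ over the classes of embeddings in $G_0$ that correspond to $j_H$. The Lie algebras are identified with their duals by compatible invariant forms. The constants in (1) and (2) are nonzero and independent of $X$ and $Y$.

For the pair $(G_z,H)$, with the normalized transfer factor, (2) reads
$$(3)\qquad\sum_{Y_H}\Delta(Y_H,Y)\hat S^H(j_HX,Y_H)=e(G_z)\sum_j\langle inv(j_\gw,j),\dot s\rangle\,\hi^{G_z}(jX,Y).$$
This evaluation of the constant is the one used in \cite{Ka1} section 6 and \cite{FKS} 4.4. It rests on the value of the transfer factor on the Kostant section \cite{Ko}, and on the comparison of Weil indices with $\varepsilon$-factors and Kottwitz signs in \cite{Ka1} section 4.

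The factor $\Delta(j_HX,jX)$ depends on $X$ only through the $a_\alpha$ for symmetric $\alpha$, modulo norms. For $X$ large it is constant on $X+\gt_1^\perp$. So (1), (2) and (3) remain true with $\hi_1$ in place of $\hi$. From now on, stable sums are formed with $\hi_1$.

We also need the descent of transfer factors (\cite{LS2} theorem 1.6.A and 1.7; see also \cite{MW3} I.5). Let $\gamma_0\in G_z(F)$ be semisimple, with connected centralizer $G_0$. There are finitely many semisimple elements $\delta_i\in H_1(F)$ and constants $c_i$ with the following properties. The connected centralizer of the image of $\delta_i$ in $H$ is an endoscopic group of $G_0$, with transfer factor $\Delta_i$. Let $S$ be a stably invariant function on $H_1(F)$ that transforms under the kernel of $H_1\to H$ by the character attached to the $z$-pair. Then, for $Y$ in a neighbourhood of $0$ in $\g_0(F)$ that does not depend on $S$,
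$$(4)\qquad\sum_\delta\Delta(\delta,\gamma_0e^Y)S(\delta)=\sum_ic_i\sum_{Y_i}\Delta_i(Y_i,Y)S(\delta_ie^{Y_i}).$$
Here we have fixed a splitting of $\mathfrak{h}_1\to\mathfrak{h}$. For $\gamma_0=1$ there is a single term, with $\delta_i=1$ and $c_i=1$.

\subsection{A separation lemma}

Let $T$ be one of the tori of 1.3. Let $\gamma_0\in G_z(F)$ be semisimple, with connected centralizer $G_0$. Let ${\cal J}_0$ be a set of representatives for the $G_0(F)$-classes of embeddings $T\to G_0$ that are admissible as embeddings in $G_z$. It is finite. Fix $\gt_1$ and $\epsilon$ so that proposition 1.2(ii) holds for $G_0$ and all the tori $jT$. Choose $Y_1\in\gt_0$ and a lattice $\gt_2\subset\gt_0$ such that, for $j\in{\cal J}_0$ and $Y\in Y_1+\gt_2$:

$jY\in\g_0(\epsilon)$, and $\gamma_0e^{jY}$ is strongly regular in $G_z$;

the factors $\eta_{R'}(e^{wY})$, for $w\in W^\Gamma$, are defined and independent of $Y$.

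These choices do not involve $X$. We call the compact sets $j(Y_1+\gt_2)$ the {\it test sets}. For a function $f$ on the regular elliptic elements of $\g_0(\epsilon)$, put
$$\ell_j(f)=\vol(\gt_2)^{-1}\int_{Y_1+\gt_2}f(jY)\,\psi(-\langle X,Y\rangle)\,dY.$$
Let ${\cal F}(G_0)$ be the space of such functions spanned by the $\hi_1^{G_0}(jX,\cdot)$, for $j\in{\cal J}_0$.

\ass{Lemma}{Let $X$ be large and let $j,j'\in{\cal J}_0$. Then $\ell_j(\hi_1^{G_0}(j'X,\cdot))$ is nonzero if and only if $j=j'$. In particular, an element of ${\cal F}(G_0)$ that vanishes on the test sets is zero.}

Proof. By proposition 1.2(ii), $\hi_1^{G_0}(j'X,jY)$ is the normalized character, at $e^{jY}$, of a representation of $G_0(F)$ attached to $j'T$. We compute it by 1.2(1). It is a sum over the embeddings conjugate to $j'$ under $G_0(F)$ that have image $jT$. Each of them has the form $j\circ w$, with $w\in W^\Gamma$. On $Y_1+\gt_2$, the corresponding term is a nonzero multiple of $\psi\langle wX,Y\rangle$. By 1.1(1), $\ell_j$ kills all these terms except the one with $w=1$. That term occurs if and only if $j'=j$. $\square$

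\subsection{Proof of (i)}

There are finitely many classes of elliptic maximal tori, and they are compact modulo $A_G(F)$. The functions that we compare transform under $A_G(F)$ by the character $\theta$. So, here and in 4.4, it suffices to work near one semisimple element $\gamma_0$ at a time. The bound on $r$ may depend on $\gamma_0$, provided that the neighbourhood does not depend on $\varphi$.

Let $\cC$ be a fixed compact set of strongly regular elliptic elements of $G(F)$. By 1.2(1), for $r$ large and $\gamma\in\cC$,
$$(1)\qquad S\Phi_\varphi(\gamma)=\sum_jc(j)\,(\theta\eta)(j^{-1}\gamma).$$
The sum is over all the admissible embeddings $j:T\to G$ whose image contains $\gamma$, and $c(j)$ depends only on the $G(F)$-class of $j$.

Apply 4.2 with $\gamma_0=1$. By proposition 1.2(ii), the function $f(Y)=S\Phi_\varphi(e^Y)$ is a stable sum. By 4.1(1), $\ell_j(f)$ is independent of $j$. On the other hand, (1) and 1.1(1) give $\ell_j(f)=c(j)\eta(e^{Y_1})$. Therefore:

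(2) the constant $c(j)$ is independent of $j$; so, for $r$ large, $S\Phi_\varphi$ takes equal values at stably conjugate elements of $\cC$.

The same computation shows that, if $\sum_jb_j\Phi_{\pi_j}$ is stably invariant, then all the $b_j$ are equal. This is the uniqueness in (i).

Now let $\gamma_0$ be arbitrary, and put $f(Y)=S\Phi_\varphi(\gamma_0e^Y)$ for $Y\in\g_0(\epsilon)$. By proposition 1.2(iii),
$$f=\sum_{j\in{\cal J}_0}b_j\,\hi_1^{G_0}(jX,\cdot)$$
for some coefficients $b_j$. Put $\nu_j=\ell_j(\hi_1^{G_0}(jX,\cdot))$, which is nonzero by the lemma. Let $j$ and $j'$ be stably conjugate in $G_0$. Applying $\ell_j$ and $\ell_{j'}$ to their stable sum gives $\nu_j=\nu_{j'}$. Applying them to $f$ and using (2) gives $b_j\nu_j=b_{j'}\nu_{j'}$. So $b_j=b_{j'}$, that is:

(3) $f$ is a combination of stable sums.

Let $\gamma=\gamma_0e^Y$ be strongly regular elliptic, and let $\gamma'=g\gamma g^{-1}\in G(F)$ with $g\in G(\bar F)$. Then $\gamma'=\gamma'_0e^{Y'}$, where $\gamma'_0=g\gamma_0g^{-1}\in G(F)$. The map $\Ad(g)$ is an inner twist from $G_0$ to the connected centralizer $G'_0$ of $\gamma'_0$. Since $H^1(F,G_0)$ is finite, there are finitely many possibilities for $\gamma'_0$ and the twist, up to conjugation. Fix one of them.

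By (3) and 4.1(1), $f$ transports by this twist to an element of ${\cal F}(G'_0)$. The function $Y'\mapsto S\Phi_\varphi(\gamma'_0e^{Y'})$ also belongs to ${\cal F}(G'_0)$. By (2), the two functions agree on the test sets. By the lemma they are equal. Thus $S\Phi_\varphi(\gamma')=S\Phi_\varphi(\gamma)$. $\square$

\subsection{Proof of (ii)}

The torus attached to $\varphi_1$ is an extension $T_1$ of $T$. Fix an admissible embedding $j_H:T_1\to H_1$. We use for $H_1$ the restriction of our $\chi$-data. Let $\theta_1$ be the character of $T_1(F)$ attached to $\varphi_1$, and let $\eta_H$ be the analogue of $\eta$.

Let $j:T\to G_z$ be admissible, and let $t_1\in T_1(F)$ have strongly regular image $t\in T(F)$. We compute $\Delta(j_Ht_1,jt)$ with the $a$-data $(a_\alpha)$ and with our $\chi$-data, cf. \cite{LS1} sections 3 and 4.4. The normalizing constant and the cohomological factors $\Delta_I$ and $\Delta_{III_1}$ depend on $j$ but not on $t_1$. The factor $\Delta_{II}$ is $\eta(t)/\eta_H(t)$. The factor $\Delta_{III_2}$ is the character that compares the $L$-embeddings of the torus for $G$ and for $H_1$. By the definition of $\theta$ and $\theta_1$, it equals $\theta(t)/\theta_1(t_1)$. So
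$$(1)\qquad\Delta(j_Ht_1,jt)\,\theta_1(t_1)\eta_H(t)=C(j)\,(\theta\eta)(t),$$
with $C(j)$ independent of $t_1$. The character $\Delta_{III_2}$ belongs to a finite set that does not depend on $\varphi$. On a fixed small lattice, $\theta_1$ therefore has the same derivative $X$ as $\theta$.

Let $\Psi(\gamma)$ be the difference between the two sides of (ii). Fix a compact set $\cC$ of strongly regular elliptic elements of $G_z(F)$, and let $\gamma\in\cC$. The corresponding elements $\delta$ can be taken in a fixed compact set of strongly regular elements. By 4.3(1) and 4.3(2) for $H_1$, the value $S\Phi_{\varphi_1}(\delta)$ is a constant times the sum of the $\theta_1(t_1)\eta_H(t)$, over the $t_1$ such that $j_Ht_1$ is stably conjugate to $\delta$. The pairs $(\delta,t_1)$ correspond bijectively to the admissible embeddings $j$ whose image contains $\gamma$, through $t=j^{-1}\gamma$. Using (1) on the left side and 1.2(1) on the right side, we get, for $r$ large and $\gamma\in\cC$,
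$$(2)\qquad\Psi(\gamma)=\sum_jC'(j)\,(\theta\eta)(j^{-1}\gamma).$$
The number $C'(j)$ depends on the $G_z(F)$-class of $j$, but not on $\gamma$ or on $\cC$.

By proposition 1.2(ii) for $G_z$ and for $H_1$, and by 4.1(3) and 4.1(4), $\Psi$ vanishes on a fixed neighbourhood of $1$. Choose the test sets for $\gamma_0=1$ inside this neighbourhood, and apply $\ell_j$ to (2). We obtain $C'(j)\eta(e^{Y_1})=0$. So all the $C'(j)$ vanish, and:

(3) for each fixed $\cC$, the function $\Psi$ vanishes on $\cC$ when $r$ is large.

Finally, let $\gamma_0\in G_z(F)$ be semisimple, with connected centralizer $G_0$. By proposition 1.2(iii), the right side of (ii), evaluated at $\gamma_0e^Y$, belongs to ${\cal F}(G_0)$. The left side is given by 4.1(4). By 4.3(3) for $H_1$, each function $Y_i\mapsto S\Phi_{\varphi_1}(\delta_ie^{Y_i})$ is a combination of stable sums. By 4.1(2), its transfer belongs to ${\cal F}(G_0)$. All of this holds on a neighbourhood of $0$ that does not depend on $\varphi$.

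So the function $Y\mapsto\Psi(\gamma_0e^Y)$ belongs to ${\cal F}(G_0)$. It vanishes on the test sets by (3). By lemma 4.2 it is zero. $\square$

\bigskip

\section{Appendix}

This section contains the computations with the Weil representation that were used above. Let $T$ be elliptic, and keep the notation of 2.1. Let $R'\subset R$ be stable under $\Gamma$ and $-1$. Let $V'\subset V$ be the corresponding symplectic subspace, with its self-dual measure, and let $(h,\cS)$ be its Heisenberg representation.

Call $t\in T(F)$ generic if $1-t$ is invertible on $V'$. For such $t$, put $\kappa(t)=(t+1)(t-1)^{-1}$ and
$$q_t(B)=\tfrac12\Omega((t-1)^{-1}B,B)=\tfrac14\Omega(\kappa(t)B,B).$$
Following Howe, define an operator on $\cS$ by
$$M(t)=|\det(1-t)|^{1/2}\int_{V'}h(tA)h(-A)\,dA=|\det(1-t)|^{-1/2}\int_{V'}\psi(q_t(B))\,h(B)\,dB.$$
On each vector, the integrals over large lattices stabilize. A translation of $A$ shows that $M(t)h(B)=h(tB)M(t)$. So, if $t$, $t'$ and $tt'$ are generic, $M(t)M(t')$ is a multiple of $M(tt')$. We find the multiple by comparing the two kernels at $B=0$. Since
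$$\kappa(t)+\kappa(t')=\frac{2(tt'-1)}{(t-1)(t'-1)},$$
the determinants cancel, and the multiple is the Weil index of $q_t+q_{t'}$; cf. \cite{We}, \cite{Th}.

This index is a product over the orbits of $\Gamma\times\{\pm1\}$ in $R'$. For an asymmetric root the form is hyperbolic and the index is $1$. For a symmetric root $\alpha$, the summand of $V'$ is a line over $F_\alpha$. In a fixed basis, the form is $x\mapsto\tr_{F_{\pm\alpha}/F}(b_0b\,N_{F_\alpha/F_{\pm\alpha}}(x))$, where $b_0$ is a constant and
$$b=\frac{a_\alpha(\alpha(tt')-1)}{(\alpha(t)-1)(\alpha(t')-1)}\in F_{\pm\alpha}^\times.$$
Its index is a constant times $sgn_\alpha(b)=\chi_\alpha(b)$. Taking the product over the orbits, we find a constant $c(T,R')\neq0$, independent of $X$, such that
$$M(t)M(t')=c(T,R')^{-1}\frac{\eta_{R'}(tt')}{\eta_{R'}(t)\eta_{R'}(t')}\,M(tt').$$
A map that is multiplicative on a dense open subset of a group extends uniquely to a homomorphism. Hence:

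(1) there is a unique representation $\omega$ of $T(F)$ on $\cS$ such that $\omega(t)=c(T,R')\eta_{R'}(t)M(t)$ for generic $t$.

It satisfies $\omega(t)h(B)\omega(t)^{-1}=h(tB)$. It is smooth, because on each vector it is locally constant on the generic set. It is trivial on the common kernel of the roots in $R'$. It is the tensor product of the representations attached to the orbits in $R'$.

(2) If $u\in{\cal A}^\times$ carries the form attached to a family $(a'_\alpha)$ to the form attached to $(a_\alpha)$, then $u$ identifies the corresponding representations $\omega$.

Indeed, it identifies the operators $M(t)$, and the two functions $\eta_{R'}$ are proportional. Two representations that differ by a constant factor on a dense set are equal.

Put $\cL'=\cL\cap V'$ and $\cL'^\sharp=\cL^\sharp\cap V'$. Traces are taken on the space of vectors fixed by $h(\cL'^\sharp)$.

(3) Let $t$ be generic. Suppose that the lattice ${\cal M}=(1-t)^{-1}\cL'^\sharp$ is contained in $\cL'$, and that $\psi(\frac12\Omega)$ is trivial on ${\cal M}\times{\cal M}$. Then
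$$\tr\omega(t)=c(T,R')\,\eta_{R'}(t)\,|\det(1-t;V')|^{-1/2},$$
and $\tr(\omega(t)h(B))=0$ for every $B\in\cL'$ that is not in $(1-t)\cL'$.

Proof. For a test function $f$ on $V'$, put $h(f)=\int f(B)h(B)\,dB$. The trace of $h(B)h(f)$ is $f(-B)$. Take for $h(f)$ the projector onto the vectors fixed by $h(\cL'^\sharp)$. Then the trace of $M(t)$ is $|\det(1-t)|^{-1/2}$ times the average of $\psi\circ q_t$ over $\cL'^\sharp$. This average is $1$, because $\cL'^\sharp\subset{\cal M}$. This proves the first formula.

For $A\in{\cal M}$, the operator $h(t^{-1}A)h(-A)$ is the identity on our space. So conjugation by $h(A)$ multiplies $\omega(t)h(B)$ by $\psi(\Omega(t^{-1}A,B))$. If the trace is nonzero, $B$ must lie in the dual of ${\cal M}$, which is $(1-t)\cL'$. $\square$

\bigskip

{\bf Index of notation}

$a_\alpha$ 1.1; ${\cal A}$ 2.1; $c(T,R')$ 5; $\eta$, $\eta_{R'}$ 1.1; ${\cal F}(G_0)$ 4.2; $\Phi_\pi$ 1.1; $\g(\epsilon)$ 1.1; $h$ 2.2; $\hi^G$, $\hi_1^G$ 1.1; $j_\gw$ 1.3; $\gj$, $\gj^\sharp$, $J$, $J^\sharp$ 2.1; $K$ 2.2; $\ell_j$ 4.2; $\cL$, $\cL^\sharp$, $\Lambda$ 2.1; $m(X)$ 1.1; $\mu_X$ 1.1; $\omega$ 5; $\Omega$ 2.1; $\pi(T,\theta)$ 2.2; $\pi_j$, $\Pi_\varphi$ 1.3; $\rho$ 2.2; $\hat S^{G_0}$ 4.1; $S\Phi_\varphi$ 1.4; $\gt_0$, $\gt_1$ 1.1.

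\end{document}
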